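\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Sl}{SL}
\DeclareMathOperator{\Gl}{GL}

\begin{document}

\title[Orbital integrals and germ expansions]{Orbital integrals and germ expansions for reductive groups over local fields of arbitrary positive characteristic}
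\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Shalika's germ expansion for every connected reductive group over a local field of positive characteristic, in a form that allows for infinitely many unipotent classes. The main step is to show that the orbital integral of every element defined over a global field converges, on the group, on its Lie algebra and on the dual. This is done by counting in an infinite class field tower. We then prove that these integrals span a dense subspace of the invariant distributions. No restriction is placed on the characteristic.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected reductive group over a local nonarchimedean field $F$. When $F$ has characteristic zero, harmonic analysis near the identity of $G(F)$ is governed by the unipotent classes and the nilpotent orbits. Their invariant measures define distributions, by the theorem of Deligne and Ranga Rao \cite{RR}. These distributions are the terms of Shalika's germ expansion \cite{Sha} and, after Fourier transform, of the local character expansion \cite{HC}.

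In characteristic $p$, orbital integrals are known to converge for general linear groups \cite{Lau} and, by recent work of Kim and Park, for unitary groups \cite{KP}. McNinch \cite{McN} treats unipotent and nilpotent elements when $p$ is good and the orbits are separable, and arbitrary elements when $p$ is also large compared with the rank. Shalika's argument applies when the unipotent classes are finite in number and their integrals converge.

For small $p$ the usual tools are missing. There is no Jacobson--Morozov theorem and no rational Jordan decomposition, centralizers need not be smooth, and there may be uncountably many unipotent classes. Even $\Sl(2)$ in characteristic two has been understood only recently. For its depth-zero supercuspidal representations, Karaganis and Nevins \cite[Theorem 1.3]{KN} replace the local character expansion by a family of finite expansions whose length grows with the resolution, and they note that the convergence of nilpotent orbital integrals is not available in that setting. For the same group, Labesse \cite{Lab} obtains a substitute for Shalika's expansion from endoscopy, and raises the problem of finding one in general.

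In this paper we treat all $G$ and all $p$. Let $V$ denote one of $G$, $\g$ or $\g^*$, on which $G$ acts by conjugation.

\begin{thm}[Theorem~\ref{T:conv}]\label{T:1}
Let $G$ be a connected reductive group over a global function field $k$, let $F$ be any completion of $k$, and let $y\in V(k)$. Then the stabilizer $Z_y$ of $y$ in $G(F)$ is unimodular, and
$$
O_y(f)=\int_{G(F)/Z_y} f(g\cdot y)\,dg
$$
converges absolutely for every $f\in C_c^\infty(V(F))$.
\end{thm}

This covers all local orbital integrals of the rational elements that index the geometric side of the trace formula. It is also enough for local purposes. Every reductive group over a local field $F$ of characteristic $p$ descends to a dense global subfield $k$. Having fixed such a model, we call a point of $V(F)$ \emph{algebraic} if its coordinates are algebraic over $k$. Theorem~\ref{T:1} applies to every algebraic point.

\begin{thm}[Proposition~\ref{P:spec} and Theorem~\ref{T:dens}]\label{T:2}
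The stabilizer of every point of $V(F)$ is unimodular. Let $X$ be a closed $G$-stable $k$-subscheme of $V$. If $f\in C_c^\infty(X(F))$ satisfies $O_y(f)=0$ for all algebraic $y\in X(F)$, then every invariant distribution on $X(F)$ vanishes on $f$.
\end{thm}

Taking $X$ to be the unipotent variety, we arrive at the germ expansion.

\begin{thm}[Theorem~\ref{T:germ}]\label{T:3}
Let $G$ be a connected reductive group over a local field $F$ of positive characteristic, and let $K\subset G(F)$ be a compact open subgroup. There exist unipotent elements $u_1,\dots,u_m$ with convergent orbital integrals, an invariant neighbourhood $\Omega$ of the identity, and functions $\Gamma_1,\dots,\Gamma_m$ such that
$$
O_\gamma(f)=\sum_{i=1}^m \Gamma_i(\gamma)\,O_{u_i}(f)
$$
for all regular semisimple $\gamma\in\Omega$ and all bi-$K$-invariant $f\in C_c^\infty(G(F))$.
\end{thm}

As in \cite{KN}, finitely many classes suffice at each resolution $K$, and the list depends on $K$. We deduce an expansion of characters on the elliptic set in Corollary~\ref{C:char}.

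The proof of Theorem~\ref{T:1} uses nothing about the structure of the orbit. Let $k'/k$ be an extension of degree $N$ in which the given place splits completely. The $N$th power of any partial sum for $O_y(f)$ is then bounded by a weighted count of $G$-bundles on the curve of $k'$, each equipped with a meromorphic automorphism or a Higgs field. The weights cancel the number of these extra structures, up to a factor $c^N$, and what remains is a number of isomorphism classes of bundles. In a class field tower the genus is $O(N)$. There this number is $O(c^N)$, with $c$ \emph{independent of the partial sum}. Taking $N$th roots gives the result.

That a global integral can force local convergence is an old idea; see for example \cite{Weil}. Here the global integral diverges, and the tower is what lets us use it. The towers are those of Golod--Shafarevich and Serre \cite{Ser,Sch}, and our reduction theory is a uniform version of that of Harder \cite{Har} and Springer \cite{Spr}. For Theorem~\ref{T:2} we use Kato's relative perfection \cite{Kato}, ultraproducts in the manner of \cite{BDLD}, and a Grothendieck--Serre type statement whose proof is in the spirit of \cite{GGM,BCS}.

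Some questions are left open. We do not prove that $O_y$ converges for every transcendental $y\in V(F)$, because our bound depends on the height of $y$; see however Remark~\ref{R:smooth}. Theorems~\ref{T:2} and~\ref{T:3} do not need this. We also do not address the linear independence of the germs $\Gamma_i$, or their relation to endoscopy.

Section~\ref{S:2} fixes notation, and Section~\ref{S:3} introduces the tower. We develop reduction theory along the tower in Section~\ref{S:4} and prove Theorem~\ref{T:1} in Section~\ref{S:5}. After an interlude on torsors in Section~\ref{S:6}, we prove Theorem~\ref{T:2} in Section~\ref{S:7}. Section~\ref{S:8} contains Theorem~\ref{T:3}, its consequence for characters, and the example of $\Sl(2)$.

\section{Notation and background}\label{S:2}

\subsection{The field}
Let $k$ be a global field of characteristic $p$, let $v$ be a place of $k$, and put $F=k_v$. Write $\RR$ for the integers of $F$, $\PP$ for the maximal ideal, and $q=|\RR/\PP|$. Fix a uniformizer $t\in k$ at $v$. Let $k^h$ be the algebraic closure of $k$ in $F$. Replacing $k$ by a finite extension inside $k^h$ changes neither $F$ nor $k^h$, and we do so freely.

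Call a $k$-algebra $R$ \emph{$t$-perfect} if each $r\in R$ is uniquely of the form $\sum_{i=0}^{p-1}t^ir_i^p$. The $r_i$ are the \emph{components} of $r$. The fields $k$, $k^h$ and $F$, the separable closure $F^s$, and all ultrapowers of $F$ are $t$-perfect. An extension of a $t$-perfect field is separable if and only if $t$ does not become a $p$th power in it.

\begin{lem}\label{L:approx}
Let $k_1\supset k$ be a $t$-perfect subfield of $F$ that is algebraically closed in $F$. Then $X(k_1)$ is dense in $X(F)$ for every $k_1$-scheme $X$ of finite type. Base change identifies the finite extensions of $k_1$ with those of $F$. It also identifies the isomorphism classes of connected reductive groups over them, and preserves split ranks.
\end{lem}

\begin{proof}
Since $F/k_1$ is separable, an $F$-point is a smooth point of its Zariski closure in $X$. As $k_1$ is dense and henselian, \'etale coordinates give the first assertion. The others follow in the standard way from this and Krasner's lemma; see \cite[\S3.5]{GGM}.
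\end{proof}

In particular, every connected reductive $F$-group is defined over $k$, after enlarging $k$.

\subsection{Groups and orbital integrals}
Let $G$ be a connected reductive $k$-group, and let $K\subset G(F)$ be a compact open subgroup of volume one. If $Z_y$ is unimodular and $f$ is $K$-invariant, then
\begin{equation}\label{E:sum}
O_y(f)=\sum_{g\in Z_y\backslash G(F)/K}\frac{f(g^{-1}\cdot y)}{\vol(Z_y\cap gKg^{-1})}.
\end{equation}
A \emph{coboundary} is a finite sum of test functions of the form $f-{}^gf$. Coboundaries are exactly the test functions killed by all invariant distributions. A coboundary on a closed invariant subset extends to a coboundary on the whole space.

\subsection{Specific notation}
Enlarge $k$ so that a maximal $k$-split torus $A_0$ of $G$ remains maximal split over $F$. Embed $G$ in $\Sl(n)$ so that $A_0$ is diagonal. Fix a minimal parabolic $k$-subgroup $P_0\supset A_0$. For a standard parabolic $k$-subgroup $P=MU$, let $A_M$ be the maximal split central torus of $M$, and let $2\rho_P$ be the sum of its weights on the Lie algebra of $U$.

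Choose a maximal $k$-torus $T\supset A_0$, a finite Galois extension $l/k$ splitting $T$, and a Borel subgroup $B$ over $l$ with $T\subset B\subset P_0$. Dominance refers to $B$. For a simple root $\alpha$ of $T$, let $P_\alpha\supset B$ be the corresponding maximal parabolic subgroup. Let $\varpi$ be the id\`ele of $k$ equal to $t$ at $v$ and to $1$ elsewhere. For $\lambda\in X_*(T)$ put
$$
a_\lambda=\lambda(\varpi)^{-1}.
$$

\section{On heights in a class field tower}\label{S:3}

\subsection{The tower}
By weak approximation, there are separable quadratic extensions of $k$ that are split at $v$ and ramified at as many places as we like. When there are enough ramified places, the Golod--Shafarevich theorem shows that such a field has an infinite unramified pro-$2$ extension in which both places above $v$ split completely; see \cite{Ser} and \cite[\S2]{Sch}. With the Hurwitz formula this gives the following.

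\begin{lem}\label{L:tower}
There is a family of separable extensions $k'/k$, of unbounded degrees $N=[k':k]$, in which $v$ splits completely and whose genera are $O(N)$.
\end{lem}

From now on $k'$ runs over this family and $l'=lk'$. The genus of $l'$ is also $O(N)$, and the constant fields of $k'$ and $l'$ have bounded size. Since $k'$ embeds in $F$, the group $G$ has the same standard parabolic subgroups and tori $A_M$ over $k'$ as over $k$.

\emph{Through Section~\ref{S:5}, the letter $c$ denotes a positive constant that is independent of $k'$ and of the ad\`elic elements under discussion.} Its value may change from line to line.

\subsection{Heights}
Let $L$ be $k'$ or $l'$, with ad\`ele ring $\A_L$ and integral ad\`eles $\widehat\RR_L$. We abbreviate $\A'=\A_{k'}$. For $x\in\A_L^m$ and for an id\`ele $a$, set
$$
h(x)=\frac1{[L:k]}\sum_w\log\max(1,|x_1|_w,\dots,|x_m|_w),\qquad \deg a=\frac{\log|a|}{[L:k]}.
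$$
These quantities are Galois invariant and do not change when $L$ is enlarged. We have $\deg\varpi=-\log q$. By the product formula,
\begin{equation}\label{E:prod}
h(a\xi)\geq\deg a\qquad\text{for all nonzero }\xi\in L^m.
\end{equation}
We use $h$ on $G$ through $G\subset\Sl(n)$, and on vector spaces through fixed bases. The set $\KK_L=\{g\in G(\A_L)\mid h(g)=0\}$ is a compact open subgroup, under which $h$ is bi-invariant. Write $\KK=\KK_{k'}$.

We call an element \emph{bounded} if its height is at most $c$. A fixed morphism $\phi$ of affine varieties satisfies $h(\phi(x))\leq c(h(x)+1)$. Thus products, inverses, Galois conjugates and images under fixed morphisms of bounded elements are bounded.

\begin{lem}\label{L:count}
For each $c_1$ there is a $c$ with the following properties. The set $\{h\leq c_1\}$ in $G(\A_L)$ is a union of at most $c^N$ cosets $g\KK_L$, and it contains at most $c^N$ points of $G(L)$. The set $\{h\leq c_1\}$ in $\A_L^m$, for fixed $m$, is a union of at most $c^N$ cosets of $\widehat\RR_L^m$.
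\end{lem}

\begin{proof}
At a place $w$, the elements whose largest entry has absolute value $q_w^j$ with $j\geq1$ form at most $q_w^{sj}$ cosets, where $s=n^3$ or $s=m$. The sum of $\exp(-(s+2)[L:k]h)$ over all cosets is therefore at most $\zeta_L(2)\leq\zeta_k(2)^{[L:k]}$. This bounds the numbers of cosets. Each coset $g\KK_L$ contains at most $|G(L)\cap\KK_L|$ rational points, and $G(L)\cap \KK_L$ consists of matrices over the constant field.
\end{proof}

\begin{lem}\label{L:RR}
There is a constant $c_0>0$ such that $\A_L=L+a\widehat\RR_L$ whenever $\deg a\geq c_0$. Every id\`ele lies in $L^\times\varpi^{\mathbb Z}b$ for some id\`ele $b$ with $b$ and $b^{-1}$ bounded.
\end{lem}

\begin{proof}
The first assertion is the Riemann--Roch theorem together with the bound on the genus. Increasing $c_0$, we also have $L\cap a\widehat\RR_L\neq0$ when $\deg a\geq c_0$. Multiply a given id\`ele $a$ by a power of $\varpi$ so that $c_0\leq\deg a\leq c_0+\log q$, and choose a nonzero $\xi$ in this intersection. Then $\xi a^{-1}$ is integral and has bounded degree, so $b=a\xi^{-1}$ will do.
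\end{proof}

\section{Reduction theory along the tower}\label{S:4}

\subsection{The split case}
The next two lemmas are classical for a single field \cite{Har,Spr}. We recall their proofs in order to follow the constants.

\begin{lem}\label{L:split}
Every $g\in G(\A_{l'})$ has the form $\delta a_\lambda x$, with $\delta\in G(l')$, $\lambda\in X_*(T)$ dominant, and $x$ bounded.
\end{lem}

\begin{proof}
Fix a Chevalley model of $(G,B,T)$ over the constant field of $l$. Its integral ad\`elic points are bounded. For $\delta\in G(l')$, write $\delta^{-1}g=us\kappa$ by the Iwasawa decomposition, with $u$ in the unipotent radical $U_B$, $s\in T(\A_{l'})$ and $\kappa$ integral. Choose $\delta$ to maximize $\deg 2\rho_B(s)$.

Let $\alpha$ be a simple root. Varying $\delta$ by the rank-one Levi subgroup of $\alpha$, we see that $us$ defines a vector bundle of rank two, up to twist, together with a line subbundle of maximal degree. By the Riemann--Roch theorem, this degree is at least the slope of the bundle minus $cN$. In other words, $\deg\alpha(s)\geq-c$.

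Lemma~\ref{L:RR} now gives $s\in T(l')a_\lambda x_1$ with $x_1$ bounded and $\langle\alpha,\lambda\rangle\geq-c$. Adding a fixed cocharacter to $\lambda$ and changing $x_1$, we may assume that $\langle\alpha,\lambda\rangle\log q\geq c_0$ for every simple $\alpha$. Applying Lemma~\ref{L:RR} to one root group at a time gives $U_B(\A_{l'})=U_B(l')\,a_\lambda U_B(\widehat\RR_{l'})a_\lambda^{-1}$. The lemma follows.
\end{proof}

\begin{lem}\label{L:Siegel}
Let $\lambda,\mu\in X_*(T)$ be dominant, let $\eta\in G(l')$, and put $s=1+h(a_\lambda^{-1}\eta a_\mu)$. Then $|\lambda-\mu|\leq cs$. Moreover, $\eta\in P_\alpha$ for every simple root $\alpha$ with $\langle\alpha,\lambda\rangle>cs$.
\end{lem}

\begin{proof}
Let $e$ be a highest weight vector, of weight $\omega$, in a fixed irreducible representation of $G_l$. If $\eta e$ has a nonzero component of weight $\chi$, then \eqref{E:prod} applied to that component of $a_\lambda^{-1}\eta a_\mu e$ gives
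$$
\langle\omega,\mu\rangle-\langle\chi,\lambda\rangle\leq cs.
$$
Since $\langle\chi,\lambda\rangle\leq\langle\omega,\lambda\rangle$, we get $\langle\omega,\mu-\lambda\rangle\leq cs$. The opposite inequality follows on replacing $\eta$ by $\eta^{-1}$. Finitely many choices of $\omega$ give the first assertion.

Now let $\omega$ be a positive multiple of the fundamental weight of $\alpha$. If $\eta\notin P_\alpha$, then some $\chi\neq\omega$ occurs in $\eta e$. It satisfies $\langle\chi,\lambda\rangle\leq\langle\omega-\alpha,\lambda\rangle$, so $\langle\alpha,\lambda\rangle\leq cs$.
\end{proof}

\subsection{Descent to $k'$}

\begin{prop}\label{P:red}
Every $g\in G(\A')$ lies in $G(k')a_\lambda m\kappa$, where $\kappa\in G(\A')$ is bounded and, for some standard $P=MU$, the following hold.
\begin{enumerate}[(a)]
\item $\lambda\in X_*(A_M)$ is dominant, and $|\lambda|\leq c(h(g)+1)$.
\item $m\in M(\A')$, and $m=\delta x$ with $\delta\in M(l')$ and $x\in M(\A_{l'})$ bounded.
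\item Every element of $U(\A')$ lies in $U(k')\,mum^{-1}$ for some bounded $u\in U(\A')$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $g=\delta a_\nu x$ as in Lemma~\ref{L:split}. Lemma~\ref{L:Siegel}, applied to $a_\nu^{-1}\delta^{-1}=xg^{-1}$, gives $|\nu|\leq c(h(g)+1)$.

We first find $P$. For $\sigma\in\Delta=\mathrm{Gal}(l'/k')$, fix $n_\sigma\in G(l)$ normalizing $T$ and conjugating $\sigma(B)$ to $B$. Then $\sigma*\nu=n_\sigma(\sigma\nu)$ is dominant. Put $\eta_\sigma=\delta^{-1}\sigma(\delta)n_\sigma^{-1}$. Since $\sigma(g)=g$, the element
$$
a_\nu^{-1}\eta_\sigma a_{\sigma*\nu}=x\,\sigma(x)^{-1}n_\sigma^{-1}
$$
is bounded. Lemma~\ref{L:Siegel} gives a constant $c_1$ such that $|\nu-\sigma*\nu|\leq c_1$, and such that $\eta_\sigma\in P_\alpha$ whenever $\langle\alpha,\nu\rangle>c_1$.

Let $P$ be the intersection of the $P_\alpha$ for which $\langle\sigma*\alpha,\nu\rangle>c_1$ for all $\sigma\in\Delta$. Then $n_\sigma$ conjugates $\sigma(P)$ to $P$, and $\eta_\sigma\in P$. Hence $\delta P\delta^{-1}$ is defined over $k'$. Multiplying $g$ and $\delta$ on the left by an element of $G(k')$, we may assume that this group contains $P_0$. It then equals $P$, so $P=MU$ is standard and $\delta\in P(l')$. The simple roots of $M$ are bounded on $\nu$, and $\nu$ is $*$-invariant up to a bounded error. Thus $\nu$ lies at bounded distance from a dominant $\lambda\in X_*(A_M)$, which satisfies (a).

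Next write $g=u_1m_1\kappa_1$ with $u_1\in U(\A')$, $m_1\in M(\A')$ and $\kappa_1$ bounded. This is possible because $P\backslash G$ is projective and $G\to P\backslash G$ has Zariski-local sections over $k$. The element $a_\nu^{-1}\delta^{-1}u_1m_1=x\kappa_1^{-1}$ of $P(\A_{l'})$ is bounded. Projecting it to $M$ shows that $a_\lambda^{-1}m_1=\delta_2x_2$ with $\delta_2\in M(l')$ and $x_2$ bounded. Put
$$
m=a_\mu a_\lambda^{-1}m_1=\delta_2a_\mu x_2,
$$
where $\mu\in X_*(A_M)$ is a fixed cocharacter that is sufficiently large on the roots of $U$. Then (b) holds.

For (c), filter $U$ by normal $k$-subgroups of $P$ whose successive quotients $W$ are linear representations of $M$ \cite[XXVI, 2.1]{SGA}. Give each $W$ a basis of weight vectors for $A_M$. The lattice $x_2W(\widehat\RR_{l'})$ contains $bW(\widehat\RR_{l'})$ for an id\`ele $b$ with $\deg b\geq-c$. So for large $\mu$, independent of $k'$ and $g$, Lemma~\ref{L:RR} gives
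$$
W(\A_{l'})=W(l')+mW(\widehat\RR_{l'}).
$$
Fix $\theta\in l$ with $\Tr_{l'/k'}\theta=1$; one choice for each subgroup of $\mathrm{Gal}(l/k)$ suffices. If $w\in W(\A')$ is written as $\xi+mz$ in this decomposition, then $w=\Tr(\theta\xi)+m\Tr(\theta z)$. Here $\Tr(\theta\xi)\in W(k')$ and $\Tr(\theta z)$ is bounded. Lifting along fixed sections of the quotient maps, one step of the filtration at a time, proves (c).

Finally, write $u_1\in U(k')mum^{-1}$ as in (c). Then
$$
g\in U(k')\,a_\lambda m\,(a_\lambda^{-1}ua_\lambda)\,a_\mu^{-1}\kappa_1 .
$$
Since $\lambda$ is dominant and $A_0$ is diagonal, $h(a_\lambda^{-1}ua_\lambda)\leq h(u)$. This completes the proof.
\end{proof}

\subsection{Two estimates}
The point of the first estimate is that $c$ does not depend on $R$.

\begin{cor}\label{C:classes}
For each $R$ there is a number $C(R)$, independent of $k'$, such that the elements of $G(\A')$ of height at most $R$ meet at most $C(R)c^N$ double cosets in $G(k')\backslash G(\A')/\KK$.
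\end{cor}

\begin{proof}
In Proposition~\ref{P:red} there are at most $C(R)$ choices of $(P,\lambda)$. Write $m=\delta x$ as in (b). The elements $\delta^{-1}\sigma(\delta)=x\sigma(x)^{-1}$ are rational and bounded. By Lemma~\ref{L:count}, there are at most $c^N$ possibilities for this cocycle together with the coset $x\KK_{l'}$.

If $m'=\delta'x'$ gives the same data, then $\delta'\delta^{-1}\in M(k')$, so $m'\in M(k')m\KK$. As $a_\lambda$ centralizes $M$, we may therefore take $m$ from a list of at most $c^N$ elements, keeping $\kappa$ bounded. There are at most $c^N$ choices of $\kappa\KK$.
\end{proof}

For $g\in G(\A')$, let $e(g)$ be the order of the finite group $G(k')\cap g\KK g^{-1}$.

\begin{cor}\label{C:points}
For each $c_1$ there is a $c$ such that, for all $g\in G(\A')$,
$$
\#\{\xi\in V(k')\mid h(g^{-1}\cdot\xi)\leq c_1\}\leq c^Ne(g).
$$
\end{cor}

\begin{proof}
Suppose first that $V=G$. The elements $g^{-1}\xi g$ lie in at most $c^N$ cosets of $\KK$, and each coset accounts for at most $e(g)$ of them. This proves the assertion. It also shows that $e(g\kappa)\leq c^Ne(g)$ for bounded $\kappa$.

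Now let $V$ be $\g$ or $\g^*$. By what we have just seen, we may assume that $g=a_\lambda m$ as in Proposition~\ref{P:red}. Put $\KK_U=\KK\cap U(\A')$. By (c) and Lemma~\ref{L:count}, the covolume of $U(k')$ in $U(\A')$ is at most $c^N\vol(m\KK_Um^{-1})$. Hence
$$
e(g)\geq|U(k')\cap g\KK_Ug^{-1}|\geq c^{-N}\frac{\vol(g\KK_Ug^{-1})}{\vol(m\KK_Um^{-1})}=c^{-N}q^{N\langle2\rho_P,\lambda\rangle}.
$$
Decompose $V$ into weight spaces $V_\chi$ for $A_M$. By Lemma~\ref{L:count}, the number to be estimated is at most $c^N$ times the product of the orders of the groups
$$
V_\chi(k')\cap\varpi^{-j}mV_\chi(\widehat\RR_{k'}),\qquad j=\langle\chi,\lambda\rangle .
$$
By (b) and the product formula over $l'$, such a group is zero when $j\leq-c$. For general $j$ its order is therefore at most $q^{N\max(j+c,0)\dim V_\chi}$. Finally, $\sum_\chi\max(\langle\chi,\lambda\rangle,0)\dim V_\chi=\langle2\rho_P,\lambda\rangle$.
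\end{proof}

\section{Convergence of orbital integrals}\label{S:5}

\begin{thm}\label{T:conv}
Let $y\in V(k^h)$. Then $Z_y$ is unimodular, and $O_y(f)$ converges absolutely for all $f\in C_c^\infty(V(F))$.
\end{thm}

\begin{proof}
We may assume that $y\in V(k)$. Put $Z=Z_y$ and $K=G(F)\cap\Sl(n,\RR)$, and let $J$ be the group of elements of $Z\cap K$ that are congruent to $1$ modulo $\PP$. Give $Z$ the left Haar measure with $\vol(J)=1$. Fix a compact $K$-invariant set $D\subset V(F)$ containing $y$.

Let $x_i=g_iK$, for $1\leq i\leq r$, be any points of $G(F)/K$ that lie in distinct $Z$-orbits and satisfy $g_i^{-1}\cdot y\in D$. Writing stabilizers as subscripts, we claim that
\begin{equation}\label{E:claim}
\Sigma:=\sum_{i=1}^r\frac1{\vol(Z_{x_i})}\leq c,
\end{equation}
where $c$ does not depend on $r$ or on the $x_i$. Granting this, take $r=1$ and $x_1=zK$ with $z\in Z$. We find that the modulus character of $Z$ is bounded, hence trivial. Convergence then follows from \eqref{E:sum}.

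To prove \eqref{E:claim}, let $S$ be the set of the $N$ places of $k'$ above $v$, so that $G(F)^N\subset G(\A')$. Let $\Gamma$ be the group of elements of $G(k')$ that are integral outside $S$, viewed as a subgroup of $G(F)^N$. By the product formula,
\begin{equation}\label{E:free}
\Gamma\cap J^N=\{1\}.
\end{equation}
Consider the finite set $\cX=(\bigcup_iJx_i)^N\subset(G(F)/K)^N$, with the weight
$$
w(x)=[(Z^N)_x:(J^N)_x]^{-1}.
$$
This weight is constant on $J^N$-orbits. Since $[J:J_{x_i}]/[Z_{x_i}:J_{x_i}]=1/\vol(Z_{x_i})$, the total weight of $\cX$ is $\Sigma^N$.

Fix $x=gK^N\in\cX$. Its stabilizer in $\Gamma$ has order $e(g)$, so the weight of $\Gamma x\cap\cX$ is
\begin{equation}\label{E:weight}
\frac1{e(g)}\sum_{\delta\in\Gamma,\ \delta x\in\cX}w(\delta x).
\end{equation}
Group the terms of the sum according to the value of $\xi=\delta^{-1}\cdot y\in V(k')$. Suppose that $\delta_0$ belongs to one group, and put $x'=\delta_0x$. The other members have the form $\zeta\delta_0$, where $\zeta\in\Gamma\cap Z^N$ and
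$$
\zeta x'\in\cX\cap Z^Nx'=J^Nx'.
$$
Thus $\zeta$ lies in $J^N(Z^N)_{x'}$, which is a union of $w(x')^{-1}$ cosets $J^Nz$. By \eqref{E:free}, each of these contains at most one element of $\Gamma$. So each group contributes at most $1$ to the sum.

For each $\xi$ that occurs, $g^{-1}\cdot\xi$ lies in $D$ at the places of $S$. At the other places it is the translate of $y$ by an integral matrix. Hence $h(g^{-1}\cdot\xi)\leq c_1$, with $c_1$ depending only on $y$ and $D$. By Corollary~\ref{C:points}, the quantity \eqref{E:weight} is at most $c^N$.

Finally, all these $g$ have height at most some $R$, which depends on the $x_i$ but not on $k'$. The map $\Gamma\backslash(G(F)/K)^N\to G(k')\backslash G(\A')/\KK$ is injective. By Corollary~\ref{C:classes}, the set $\cX$ therefore meets at most $C(R)c^N$ orbits of $\Gamma$. Altogether
$$
\Sigma^N\leq C(R)\,c^N,
$$
where $c$ is independent of the $x_i$. Take $N$th roots and let $N$ tend to infinity to obtain \eqref{E:claim}.
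\end{proof}

\begin{rem}\label{R:smooth}
The theorem applies to every unipotent $u\in G(F)$ whose centralizer is smooth. Indeed, the geometric unipotent classes are finite in number \cite{Lus}, so the class of $u$ comes from a locally closed subset of $G$ over $k^h$. The $G(F)$-orbit of $u$ is open in the $F$-points of this class. It thus contains an algebraic point, by Lemma~\ref{L:approx}.
\end{rem}

\section{Interlude: torsors over a ring of bounded sequences}\label{S:6}

Inseparable orbits can come in uncountable families, so most of them contain no algebraic point. We must approximate them. In this section we set up the approximation and prove the result that keeps distinct rational orbits from merging under it.

Fix a nonprincipal ultrafilter on $\mathbb N$; ``almost all'' refers to it. Let $F^*$ be the ultrapower of $F$, and let $\cO\subset F^*$ be the ring of classes of bounded sequences. It is a localization of the ultrapower of $\RR$, hence a henselian valuation ring. Its residue map is the limit $\st:\cO\to F$. Since components are continuous on $F$, the ring $\cO$ is $t$-perfect and $\st$ respects components.

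Let $k_1$ be a countable field as in Lemma~\ref{L:approx}, written as an increasing union of finitely generated $k$-algebras $R_n$. That lemma, applied to $k^h$, provides $k$-homomorphisms $\varphi_n:R_n\to k^h$ such that $\varphi_n(a)\to a$ for every $a\in k_1$. \emph{We make $\cO$ a $k_1$-algebra through $a\mapsto(\varphi_n(a))_n$.} Then $\st$ is $k_1$-linear, and both $F^*$ and $F$ are separable over $k_1$. On $k^h$ this structure map is the diagonal embedding, because $\varphi_n(a)$ is a conjugate of $a$ that tends to $a$.

\begin{prop}\label{P:torsor}
Let $H$ be a smooth affine $k_1$-group, and let $\cT$ be an $H$-torsor over $\cO$. If $\cT(F^*)\neq\emptyset$, then $\cT(\cO)\neq\emptyset$.
\end{prop}

\begin{proof}
We use induction on $\dim H$. Every $F^*$-point of the finite $\cO$-scheme $\cT/H^\circ$ is an $\cO$-point, so we may assume that $H$ is connected.

\emph{Case 1: $H$ has a nontrivial normal subgroup $H'$ that is split unipotent or a split torus.} By induction, $\cT/H'$ has an $\cO$-point. The fibre above it is an $H'$-torsor over a local ring, and so is trivial.

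\emph{Case 2: Case 1 does not hold, but $H$ has a nontrivial cocharacter $\lambda$ over $k_1$.} Then $\lambda$ is not central. Replacing it by its inverse if necessary, we may assume that the pseudo-parabolic subgroup $Q=P_H(\lambda)$ is proper. It suffices to show that every $F^*$-point of $\cT/Q$ is an $\cO$-point, since induction then applies to a fibre.

We may check this over $\cO_E=\cO\otimes_FE$, where $E/F$ is a finite separable extension such that $\cT(\cO_E)\neq\emptyset$. Thus we must show that $(H/Q)(E^*)=(H/Q)(\cO_E)$.

The space $(H/Q)(E)$ equals $H(E)/Q(E)$ by \cite[C.2.1]{CGP}. It is compact by the Iwasawa decomposition for quasi-reductive groups \cite{Sol}. Cover it by finitely many affine charts over $k_1$, with a bound on the coordinates in each. The $E^*$-points that satisfy one of these bounds are exactly the $\cO_E$-points. So $(H/Q)(\cO_E)$ is the ultraproduct of compact open sets $C_n\subset(H_n/Q_n)(E)$, where the subscript denotes specialization along $\varphi_n$.

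This set contains the base point and is stable under $\lambda(t)^{\pm1}$. The same is then true of almost all $C_n$. But $\lambda(t)^{-1}$ contracts the open cell to the base point, so $C_n$ contains all $E$-points of the open cell. These are dense, since $H_n/Q_n$ is smooth and irreducible. Hence $C_n=(H_n/Q_n)(E)$, as required.

\emph{Case 3: $H$ contains no nontrivial split torus, and its $k_1$-unipotent radical is wound.} Call an affine algebraic $k_1$-group \emph{confined} if every $F^*$-point of every torsor for it over $\cO$ is an $\cO$-point. This property passes to closed subgroup schemes and to extensions. We show that $H$ is confined.

First let $H'$ be a smooth group defined over $k^h$, with $H'(F)$ compact. By Hensel's lemma, an $H'$-torsor over $\cO$ comes from a torsor over $F$ by the diagonal embedding. Its $F^*$-points form the ultrapower of a compact set, so $H'$ is confined. By Lemma~\ref{L:approx}, this applies to all Weil restrictions to $k_1$ of anisotropic reductive groups.

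Next consider a wound unipotent group. It is a successive extension of kernels of $p$-polynomials $\Phi:\mathbb G_a^r\to\mathbb G_a$ whose principal part $\sum_i b_ix_i^{p^{m_i}}$ has no nontrivial zero over $k_1$ \cite[B.1.13, B.3.3]{CGP}. By Lemma~\ref{L:approx}, it has none over $F$ either. A torsor for such a kernel is given by $\Phi(x)=a$ with $a\in\cO$. Suppose that a solution $x$ is not in $\cO^r$. Among the indices for which $x_i^{p^{m_i}}$ has least valuation with respect to $\cO$, choose one with $m_i$ largest. Dividing the equation by $x_i^{p^{m_i}}$ and applying $\st$ gives a nontrivial zero of the principal part over $F$. This is impossible, so wound groups are confined.

It remains to treat the pseudo-reductive quotient $\bar H$ of $H$, which is anisotropic. Let $C$ be a Cartan subgroup of $\bar H$. It is commutative and pseudo-reductive. Its quotient by its maximal torus is wound, since extensions of $\mathbb G_a$ by a torus split \cite[XVII, 6.1.1]{SGA}. So $C$ is confined.

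Since $[k_1:k_1^p]=p$, the classification \cite[Theorems 5.1.1 and 10.2.1]{CGP} applies to $\bar H$. Basic non-reduced groups are pseudo-split. Basic exotic groups have the split rank of a simple group of type $B$, $C$, $F_4$ or $G_2$, and such groups over local fields are isotropic. Neither kind can occur, so $\bar H$ is standard. Its standard presentation gives a homomorphism to a product of Weil restrictions of anisotropic adjoint groups, with kernel contained in $C$. Thus $\bar H$ is confined.
\end{proof}

\section{Approximating orbits by algebraic orbits}\label{S:7}

Let $X$ be a closed $G$-stable $k$-subscheme of $V$.

\subsection{Restriction of scalars along Frobenius}
For $j\geq0$, let $X_j$ be the Weil restriction $\Res_{k/k^{p^j}}X$, regarded as a $k$-scheme through the isomorphism $k\cong k^{p^j}$. Its coordinates are the $j$-fold components of the coordinates of $X$. There are natural maps $X_{j+1}\to X_j$, and $X_j(R)=X(R)$ for every $t$-perfect $R$. For $R=F$ this identification is a homeomorphism. The group $G_j$ acts on $X_j$. It is smooth and connected \cite[A.5.11]{CGP}, so $G_j(F)$ is Zariski dense in it.

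\begin{lem}\label{L:level}
There is a $j$ such that any two points of $X(F)$ that are conjugate under $G_j(\bar F)$ are conjugate under $G(F^s)$.
\end{lem}

\begin{proof}
We have $X_j(\bar F)=X(\bar F[\epsilon]/\epsilon^{p^j})$, for an $F$-algebra structure on this ring in which $t$ maps to $t+\epsilon$. The same holds for $G$. Suppose that there is a counterexample $(y_j,z_j)$ for every $j$. These define points $y,z\in X(F^*)$. Their transporter has a point in $\bar F^*[\![\epsilon]\!]$, which is a quotient of the ultraproduct of the rings above.

Since $t+\epsilon$ is not a $p$th power, $\bar F^*(\!(\epsilon)\!)$ is separable over $F^*$. The transporter therefore contains a nonempty smooth subscheme, and so has a point over a finite separable extension of $F^*$. By \L o\'s's theorem, $y_j$ and $z_j$ are conjugate over $F^s$ for almost all $j$. This is a contradiction.
\end{proof}

Fix such a $j$, and let $d(y)$ be the dimension of the $G_j$-orbit of $y\in X(F)$. The sets
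$$
X^{<d}=\{y\in X(F)\mid d(y)<d\}
$$
form a finite filtration of $X(F)$ by closed invariant subsets.

\subsection{Specializing an orbit}
Fix $y\in X(F)$. Choose the countable field $k_1$ of Section~\ref{S:6} so that $y\in X(k_1)$. The points $y_n=\varphi_n(y)$ are algebraic and tend to $y$. They represent the image of $y$ in $X(\cO)$.

Let $H$ be the largest smooth closed $k_1$-subgroup of the stabilizer of $y$. It has the same points as the stabilizer in every separable extension of $k_1$ \cite[C.4.1]{CGP}. In particular $H(F)=Z_y$, and $H(F^*)$ is the ultraproduct of the groups $Z_{y_n}$.

\begin{lem}\label{L:return}
Let $g\in G(F^*)$. Suppose that $g\cdot y\in X(\cO)$, and that $z=\st(g\cdot y)$ satisfies $d(z)\geq d(y)$. Then $g\in G(\cO)H(F^*)$.
\end{lem}

\begin{proof}
Let $\cA=\bigcup_ik_1[G_i]$, a ring of functions on $G(F)$. Let $\cB\subset\cA$ be the union of the images of the rings $k_1[X_i]$ under the orbit map of $y$. Both are domains, and both are closed under taking components. Their fraction fields $L_\cA\supset L_\cB$ are thus $t$-perfect, and $L_\cA/L_\cB/k_1$ is a tower of separable extensions.

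Consider the fibre of $G/H\to X$ above the tautological point of $X(L_\cB)$. It has at most one point in any separable extension of $L_\cB$, and it has the tautological point over $L_\cA$. The closure of that point is geometrically reduced and has at most one point over the separable closure. It is therefore a rational point. Consequently there is a nonzero $b\in\cB$ such that
\begin{equation}\label{E:factor}
\operatorname{Spec}\cA[1/b]\to G/H\quad\text{factors through}\quad\operatorname{Spec}\cB[1/b].
\end{equation}

Evaluation at $g$ is a $k_1$-homomorphism $\cA\to F^*$. It maps $\cB$ into $\cO$, because $\cO$ is closed under taking components. Composing with $\st$, we see that $z$ lies in the Zariski closure of the $G_j$-orbit of $y$. Since $d(z)\geq d(y)$, it lies in the orbit itself. By Lemma~\ref{L:level}, $z=g_0\cdot y$ for some $g_0\in G(F^s)$.

By Zariski density there is $g_1\in G(F)$ with $b(g_1g_0)\neq0$. View $g_1$ in $G(\cO)$ diagonally. As $b\in\cB$ and $\st(g_1g\cdot y)=g_1g_0\cdot y$, we have $\st(b(g_1g))=b(g_1g_0)$. Thus $b(g_1g)$ is a unit of $\cO$. By \eqref{E:factor}, the point $g_1gH$ lies in $(G/H)(\cO)$, and hence so does $gH$. The fibre of $G\to G/H$ above $gH$ is an $H$-torsor over $\cO$ that contains the $F^*$-point $g$. It has an $\cO$-point by Proposition~\ref{P:torsor}.
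\end{proof}

\begin{prop}\label{P:spec}
The group $Z_y$ is unimodular. Suppose that $f\in C_c^\infty(X(F))$ vanishes on $X^{<d(y)}$. Then $g\mapsto f(g\cdot y)$ has compact support modulo $Z_y$. With suitable normalizations, $O_y(f)=O_{y_n}(f)$ for almost all $n$.
\end{prop}

\begin{proof}
The map $\st:H(\cO)\to H(F)$ is surjective by Hensel's lemma. Hence a compact open subset of $G(F)$ meets $Z_y$ if and only if it meets almost all $Z_{y_n}$.

Choose a compact open subgroup $K$ fixing $f$. Normalize the left and right Haar measures of all these stabilizers so that their intersections with $K$ have volume one. The measure of a given compact open subset of $G(F)$ is determined by which of finitely many cosets of a small open subgroup meet the stabilizer. It is therefore the same for $Z_y$ as for almost all $Z_{y_n}$. The latter groups are unimodular by Theorem~\ref{T:conv}, so $Z_y$ is too.

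There is a compact set $D=KD\subset G(F)$ such that, for almost all $n$, the function $g\mapsto f(g\cdot y_n)$ is supported in $DZ_{y_n}$. Otherwise, choosing $g_n$ in the support but outside ever larger such sets would contradict Lemma~\ref{L:return}. If $f(g\cdot y)\neq0$, then $f(g\cdot y_n)\neq0$ for large $n$. So $D^{-1}g$ meets almost all $Z_{y_n}$, and $g\in DZ_y$.

Now both integrals are finite sums as in \eqref{E:sum}. By the first two paragraphs, for almost all $n$ the same elements of $K\backslash D$ are identified by $Z_y$ and by $Z_{y_n}$, and the corresponding terms are equal.
\end{proof}

\subsection{The density theorem}

\begin{thm}\label{T:dens}
If $f\in C_c^\infty(X(F))$ satisfies $O_y(f)=0$ for all $y\in X(k^h)$, then $f$ is a coboundary.
\end{thm}

\begin{proof}
By Theorem~\ref{T:conv}, the hypothesis is unaffected when we add a coboundary to $f$. Suppose inductively that $f$ vanishes on $X^{<d}$, and put $Y=X^{<d+1}\smallsetminus X^{<d}$. It suffices to prove that $f|_Y$ is a coboundary in $C_c^\infty(Y)$, for then we can modify $f$ so that it vanishes on $X^{<d+1}$.

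By Proposition~\ref{P:spec}, every orbit in $Y$ is closed in $Y$ and carries an invariant measure, against which $f$ has integral zero. Suppose that $f|_Y$ is not a coboundary. By Zorn's lemma and the compactness of supports, there is a minimal closed invariant subset $Y_1\subset Y$ on which $f$ is not a coboundary.

Algebraic actions over local fields of any characteristic are constructive in the sense of \cite[6.15 and Appendix]{BZ}. By \cite[6.8]{BZ}, the set $Y_1$ therefore has a nonempty open invariant subset $Y_0$ whose orbit space is Hausdorff. By minimality we may change $f|_{Y_1}$ by a coboundary so that it is supported in $Y_0$.

Its integral over each orbit in $Y_0$ is still zero, so it is a coboundary on that orbit. It is then a coboundary on the preimage of a compact open neighbourhood in the orbit space. Finitely many disjoint such preimages cover its support. Thus $f|_{Y_1}$ is a coboundary, which is a contradiction.
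\end{proof}

\section{Some applications}\label{S:8}

\subsection{The germ expansion}
For $s\geq1$, let $\Omega_s$ be the set of $g\in G(F)\subset\Sl(n,F)$ whose characteristic polynomial is congruent modulo $\PP^s$ to that of the identity. These sets are open, closed and invariant. Their intersection is the set $\mathcal U(F)$ of unipotent elements.

\begin{thm}\label{T:germ}
Let $K\subset G(F)$ be a compact open subgroup, and let $\cH$ be the space of bi-$K$-invariant functions in $C_c^\infty(G(F))$. There exist $s\geq1$, algebraic unipotent elements $u_1,\dots,u_m$, and $f_1,\dots,f_m\in\cH$ such that
$$
\Theta(f)=\sum_{i=1}^m\Theta(f_i)\,O_{u_i}(f)
$$
for every $f\in\cH$ and every invariant distribution $\Theta$ supported in $\Omega_s$. In particular, Theorem~\ref{T:3} holds with $\Omega=\Omega_s$ and $\Gamma_i(\gamma)=O_\gamma(f_i)$.
\end{thm}

\begin{proof}
Each element of $\Omega_1$ lies in a compact subgroup, so $\Omega_1$ is contained in the union of the conjugates of a compact set. Howe's conjecture for the group asserts that the invariant distributions supported in such a set restrict to a finite-dimensional space of linear forms on $\cH$. It was proved in all characteristics by Barbasch and Moy \cite{BM}. Thus the common kernel $\cH_0\subset\cH$ of the invariant distributions supported in $\Omega_1$ has finite codimension.

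Choose $u_1,\dots,u_m$ so that the forms $O_{u_i}|_\cH$ are a basis for the span of all the $O_u|_\cH$ with $u\in\mathcal U(k^h)$. Choose $f_i\in\cH$ with $O_{u_i}(f_{i'})=\delta_{ii'}$. Let $\cH_1\supset\cH_0$ be the common kernel of the $O_{u_i}$.

By Theorem~\ref{T:dens} with $X=\mathcal U$, each $\phi\in\cH_1$ differs by a coboundary from a function that vanishes on $\mathcal U(F)$. By compactness of its support, this function vanishes on some $\Omega_s$. Choose one $s$ that serves for a basis of $\cH_1$ modulo $\cH_0$. Then every $\Theta$ as in the statement kills $\cH_1$, which contains $f-\sum_iO_{u_i}(f)f_i$.
\end{proof}

The same proof, without the appeal to \cite{BM}, gives an expansion in nilpotent orbital integrals for any finite-dimensional space of test functions on $\g(F)$ or $\g^*(F)$. There one takes $X$ to be the null cone and defines $\Omega_s$ using the invariant polynomials.

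\subsection{An expansion of characters}
Suppose that $G$ is semisimple. To an irreducible smooth complex representation $\pi$ of $G(F)$, Schneider and Stuhler \cite[\S III.4]{SS} attach an Euler--Poincar\'e function. Suitably normalized, it is a function $f_\pi$ such that the character of $\pi$ satisfies $\Theta_\pi(\gamma)=O_\gamma(f_\pi)$ at regular elliptic $\gamma$, where $\vol(Z_\gamma)=1$. When $\pi$ has depth at most $r$, one may take $f_\pi$ to be bi-invariant under a compact open subgroup depending only on $r$. Theorem~\ref{T:germ} now gives the following.

\begin{cor}\label{C:char}
For each $r\geq0$ there exist unipotent elements $u_1,\dots,u_m$, functions $\Gamma_1,\dots,\Gamma_m$ and an invariant neighbourhood $\Omega$ of the identity such that
$$
\Theta_\pi(\gamma)=\sum_{i=1}^mO_{u_i}(f_\pi)\,\Gamma_i(\gamma)
$$
for all regular elliptic $\gamma\in\Omega$ and all irreducible $\pi$ of depth at most $r$.
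\end{cor}

\subsection{Explicit results for $\Sl(2)$ in characteristic two}
Let $G=\Sl(2)$ and $p=2$, and let $K$ be the $\ell$th congruence subgroup of $\Sl(2,\RR)$, with $\ell\geq1$. The nontrivial unipotent classes are represented by $u(a)=\left[\begin{smallmatrix}1&a\\0&1\end{smallmatrix}\right]$, where $a$ runs over the uncountable group $F^\times/(F^\times)^2$. Their orbital integrals are
$$
O_{u(a)}(f)=\int_{a(F^\times)^2}\int_{\Sl(2,\RR)}f(\kappa^{-1}u(x)\kappa)\,|x|\,d\kappa\,d^\times x .
$$
We claim that $u(xb)\in Ku(x)K$ for all $b\in1+\PP^\ell$. This is clear when $x\in\RR$. Otherwise, multiply $u(x)\operatorname{diag}(b^{-1},b)$ on each side by a lower unipotent element of $K$ chosen to make the diagonal entries equal to $1$. Thus $O_{u(a)}|_\cH$ depends only on the class of $a$ in $F^\times/(F^\times)^2(1+\PP^\ell)$.

Conversely, a unipotent element with upper right entry $x\neq0$ is conjugate to $u(x)$. So the characteristic functions of the sets $Ku(a)K$, with $a$ of valuation $0$ or $-1$, separate these classes from one another and from the identity. The proof of Theorem~\ref{T:germ} therefore produces exactly
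$$
m=2q^{\lfloor\ell/2\rfloor}+1
$$
terms. The nontrivial ones are indexed by the parity of the valuation together with the square classes of units modulo $\PP^\ell$. Truncated square classes of the same kind index the branching rules in \cite{KN}.

\begin{thebibliography}{BDLD}

\bibitem[BM]{BM} D.~Barbasch and A.~Moy, \emph{A new proof of the Howe conjecture}, J. Amer. Math. Soc. \textbf{13} (2000), 639--650.

\bibitem[BDLD]{BDLD} J.~Becker, J.~Denef, L.~Lipshitz and L.~van den Dries, \emph{Ultraproducts and approximation in local rings I}, Invent. Math. \textbf{51} (1979), 189--203.

\bibitem[BZ]{BZ} I.~N. Bernstein and A.~V. Zelevinsky, \emph{Representations of the group $GL(n,F)$, where $F$ is a non-archimedean local field}, Russian Math. Surveys \textbf{31} (1976), no.~3, 1--68.

\bibitem[B\v CS]{BCS} A.~Bouthier, K.~\v Cesnavi\v cius and F.~Scavia, \emph{Generically trivial torsors under constant groups}, preprint, 2025.

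\bibitem[CGP]{CGP} B.~Conrad, O.~Gabber and G.~Prasad, \emph{Pseudo-reductive groups}, 2nd ed., Cambridge University Press, 2015.

\bibitem[GGM]{GGM} O.~Gabber, P.~Gille and L.~Moret-Bailly, \emph{Fibr\'es principaux sur les corps valu\'es hens\'eliens}, Algebr. Geom. \textbf{1} (2014), 573--612.

\bibitem[Har]{Har} G.~Harder, \emph{Minkowskische Reduktionstheorie \"uber Funktionenk\"orpern}, Invent. Math. \textbf{7} (1969), 33--54.

\bibitem[HC]{HC} Harish-Chandra, \emph{Admissible invariant distributions on reductive $p$-adic groups}, notes by S.~DeBacker and P.~J. Sally, Jr., Univ. Lecture Ser. 16, Amer. Math. Soc., 1999.

\bibitem[KN]{KN} Z.~Karaganis and M.~Nevins, \emph{Branching rules for irreducible depth-zero supercuspidal representations of $\Sl(2,F)$, when $F$ has residual characteristic $2$}, arXiv preprint, September 2025.

\bibitem[Kat]{Kato} K.~Kato, \emph{Duality theories for the $p$-primary \'etale cohomology I}, in Algebraic and topological theories, Kinokuniya, 1986, 127--148.

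\bibitem[KP]{KP} W.~Kim and M.~Park, \emph{Convergence of orbital integrals on unitary groups in positive characteristic}, arXiv:2605.10053.

\bibitem[Lab]{Lab} J.-P. Labesse, \emph{Germ expansion for $SL(2)$ in arbitrary characteristics}, arXiv:2507.05003.

\bibitem[Lau]{Lau} G.~Laumon, \emph{Cohomology of Drinfeld modular varieties, Part I}, Cambridge University Press, 1996.

\bibitem[Lus]{Lus} G.~Lusztig, \emph{On the finiteness of the number of unipotent classes}, Invent. Math. \textbf{34} (1976), 201--213.

\bibitem[McN]{McN} G.~J. McNinch, \emph{Nilpotent orbits over ground fields of good characteristic}, Math. Ann. \textbf{329} (2004), 49--85.

\bibitem[RR]{RR} R.~Ranga Rao, \emph{Orbital integrals in reductive groups}, Ann. of Math. \textbf{96} (1972), 505--510.

\bibitem[SS]{SS} P.~Schneider and U.~Stuhler, \emph{Representation theory and sheaves on the Bruhat--Tits building}, Publ. Math. IH\'ES \textbf{85} (1997), 97--191.

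\bibitem[Sch]{Sch} R.~Schoof, \emph{Algebraic curves over $\mathbb F_2$ with many rational points}, J. Number Theory \textbf{41} (1992), 6--14.

\bibitem[Ser]{Ser} J.-P. Serre, \emph{Sur le nombre des points rationnels d'une courbe alg\'ebrique sur un corps fini}, C. R. Acad. Sci. Paris S\'er. I \textbf{296} (1983), 397--402.

\bibitem[SGA3]{SGA} M.~Demazure and A.~Grothendieck, \emph{Sch\'emas en groupes}, Lecture Notes in Math. 151--153, Springer, 1970.

\bibitem[Sha]{Sha} J.~A. Shalika, \emph{A theorem on semi-simple $\mathcal P$-adic groups}, Ann. of Math. \textbf{95} (1972), 226--242.

\bibitem[Sol]{Sol} M.~Solleveld, \emph{Pseudo-reductive and quasi-reductive groups over non-archimedean local fields}, J. Algebra \textbf{510} (2018), 331--392.

\bibitem[Spr]{Spr} T.~A. Springer, \emph{Reduction theory over global fields}, Proc. Indian Acad. Sci. Math. Sci. \textbf{104} (1994), 207--216.

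\bibitem[Wei]{Weil} A.~Weil, \emph{Sur la formule de Siegel dans la th\'eorie des groupes classiques}, Acta Math. \textbf{113} (1965), 1--87.

\end{thebibliography}

\end{document}
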